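\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{prop}{~~~~Proposition}[section]
\newtheorem{theor}{~~~~Theorem}
\newtheorem{cor}{~~~~Corollary}
\newtheorem{lemma}{~~~~Lemma}[section]

\newcommand{\vf}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fw}{\mathfrak w}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fr}{\mathfrak r}
\newcommand{\CC}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\bL}{\mathbf L}
\newcommand{\bN}{\mathbf N}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\mathrm{id}}

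\title{Quasiconformal and smooth equivalence\\ of distributions of finite type coincide}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A bracket generating distribution determines a Carnot--Carath\'eodory metric up to local bi-Lipschitz equivalence. We prove the converse for equiregular distributions whose Tanaka symbols are of finite type: every quasiconformal homeomorphism between them is a smooth equivalence. The rank, the dimension and the step are arbitrary, and the symbol may vary from point to point. Hence all differential invariants of such distributions, Cartan's tensor and the fundamental form among them, are metric invariants. For Carnot groups the theorem is the Regularity Conjecture of Kleiner, M\"uller and Xie.
\end{abstract}

\section{Introduction}

Let $D$ be a smooth vector distribution on a manifold $M$, with powers $D^1=D$ and $D^{j+1}=D^j+[D,D^j]$. We always assume that $D$ is bracket generating and {\it equiregular}, i.e., that its small growth vector is constant. Two distributions are {\it equivalent} if a diffeomorphism carries one to the other. The first invariant of $D$ at a point $x$ is its {\it Tanaka symbol}, the graded nilpotent Lie algebra $\bigoplus_j D^j(x)/D^{j-1}(x)$. The symbol is of {\it finite type}, or {\it rigid}, if its Tanaka prolongation \cite{tan} is finite-dimensional.

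Finer invariants involve many derivatives of $D$. For the growth vector $(2,3,5)$ there is only one symbol, and the basic invariant is Cartan's tensor \cite{cartan}. Zelenko \cite{zelcart} identified this tensor with the fundamental form, which is built from Jacobi curves of abnormal extremals and exists also in higher dimensions \cite{zelvar}. This approach has led to canonical frames, near generic points, for all rank 2 distributions with $\dim D^3=5$ \cite{dz,dayzel}. In \cite{zelcart} Cartan's tensor is compared with the Weyl tensor of a Riemannian metric.

The Weyl tensor is invisible to bi-Lipschitz maps, since every Riemannian manifold is locally bi-Lipschitz to a Euclidean space. For distributions the corresponding question is not trivial. An inner product on $D$ defines the Carnot--Carath\'eodory distance, whose local bi-Lipschitz class depends on $D$ alone. How much of $D$ does this class remember? By Pansu \cite{pansu} and Margulis--Mostow \cite{mm} it remembers the symbol. We prove that for symbols of finite type it remembers everything: {\it any quasiconformal homeomorphism, in particular any bi-Lipschitz one, is a smooth equivalence of the distributions}.

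For left-invariant distributions on Carnot groups this statement is the Regularity Conjecture of Kleiner, M\"uller and Xie \cite[Conjecture 1.11]{kmx1}; compare \cite{ow}. It was known when the automorphisms act conformally on the first layer \cite{pansu,cc}, for products of groups for which it holds \cite{kmx1}, and for some further families, such as the nilpotent groups of flag manifolds \cite{kmx3}. For general rigid groups smoothness was known for maps of class $C^2$ \cite{ow}, and for maps that are $C^1$ or bi-Lipschitz in the Euclidean sense \cite{lelmi}; see \cite{austin} for the flat $(2,3,5)$ case. Manifolds that are not quasiconformal to their tangent cones, with symbols having essentially no automorphisms, were found in \cite{low}.

Section 2 collects the background and states the main result (Theorem \ref{main}). In section 3 we show that a quasiconformal map is smooth where all its blow-ups are affine and, on a group, where its distortion is almost maximal. In section 4 we turn a singular point into a nontrivial compactly supported map of a quotient group. In section 5 we prove that compactly supported maps impose very strong conditions on the cohomology of a symbol. In section 6 these conditions are shown to contradict finiteness of type.

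Several tools are borrowed. Section 3 follows the blow-up method of De Giorgi and Campanato. Section 4 uses the classical device of shrinking supports by commutators, and an argument with parallel fibers close to \cite{lx}. Section 5 uses the center of mass mollification of \cite{kmx1}, a complex in the style of Horrocks \cite{hor}, and extreme weight classes as in Kostant \cite{kos}.

\section{Symbols of finite type and quasiconformal maps}

{\bf 2.1 Symbols.} Let $\g=\g_1\oplus\dots\oplus\g_s$ be a graded Lie algebra generated by $\g_1$. We identify its Carnot group $G$ with $\g$ by the exponential map. Let $\delta_t$ be the dilations, $\nu=\sum j\dim\g_j$, and let $x_1$ be the $\g_1$-component of $x$. Automorphisms are always graded. An {\it affine} map is an automorphism followed by a left translation. A polynomial map or vector field $P$ has {\it degree} $j$ if $P\circ\delta_t=t^j\,\delta_t\circ P$.

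A {\it symmetry} is a diffeomorphism between connected open subsets of $G$ that preserves the left-invariant distribution $\g_1$. In the left-invariant frame the infinitesimal symmetries are the solutions of
$$(\cL v)(X):=Xv+[X,v]\ \ {\rm mod}\ \g_1=0,\qquad X\in\g_1 .$$
The polynomial solutions form a graded Lie algebra $\fs$, the Tanaka prolongation. Its negative part consists of the right-invariant fields. If $\fs_j=0$ for some $j\ge0$, then $\fs_i=0$ for all $i>j$. So the top degree of $\fs$ is locally bounded in a family of symbols of finite type. We use three facts, the last two for $\g$ of finite type.

(S1) $\g$ is of finite type if and only if ${\rm rank}\,\ad X\ge2$ for all nonzero $X\in\g_1\otimes\CC$ \cite{dr,ow}.

(S2) Call a sequence of generalized functions {\it almost polynomial of order $N$} if all its partial derivatives of order $N$ tend to zero. If $\cL v_k$ is almost polynomial of order $N$, then $v_k$ is almost polynomial of an order depending only on $N$ and $\g$. Indeed, the graded module over the enveloping algebra presented by $\cL$ is dual to $\fs$, so it vanishes in high degrees. Thus all derivatives of $v$ of high order are combinations, with polynomial coefficients, of derivatives of $\cL v$ of high order. In particular $v$ is a polynomial whenever $\cL v$ is.

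(S3) By (S2) a symmetry $\gamma$ induces an automorphism $\gamma_*$ of $\fs$. It takes the isotropy algebra $\fs(y)$ to $\fs(\gamma(y))$. The point $y$ is the only common zero of $\fs(y)$, because of the dilations centered at $y$. Hence $\gamma$ is determined by any of its germs. If $\gamma$ has a limit $y'\in G$ at a boundary point $y$, then $\gamma_*\fs(y)=\fs(y')$, and by Lie's theorem $\gamma$ extends to a symmetry near $y$.

\medskip
{\bf 2.2 Quasiconformal maps.} Let $(M,D)$ and $(M',D')$ carry Carnot--Carath\'eodory distances $d$, $d'$, and let $\dim M\geq 2$. A homeomorphism $f:M\to M'$ is {\it quasiconformal} if
$$\limsup_{r\to0}\frac{\sup\{d'(f(x),f(y)):d(x,y)\le r\}}{\inf\{d'(f(x),f(y)):d(x,y)\ge r\}}$$
is bounded in $x$. The following properties are standard \cite{pansu,mm,hk,kmx1,kmx2}.

(Q1) The maps $f$ and $f^{-1}$ are locally quasisymmetric, and globally so if $M=M'=G$. For a section $X$ of $D$ the weak derivative $Xf$ is tangent to $D'$, and locally $\int_E|Xf|^\nu\le C\,{\rm vol}\,f(E)$.

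(Q2) If $M$, $M'$ are domains in Carnot groups, then for almost every $x$ the maps $y\mapsto\delta_{1/t}(f(x)^{-1}f(x\delta_ty))$ converge as $t\to0$ to an isomorphism $A(x)$, the {\it differential}. It determines $f$ up to a left translation. Its restriction $A_1$ to $\g_1$ satisfies $A_1X=Xf_1$. The function $J=\det A$ is the Jacobian in the change of variables formula, its sign is the degree of $f$, and $|A_1|^\nu\le C|J|$.

(Q3) If $f:G\to G$ and $A$ preserves a subspace $W\subset\g_1$ almost everywhere, then $f$ permutes the left cosets of the subgroup generated by $W$.

A point is {\it regular} for $f$ if $f$ is a $C^\infty$ diffeomorphism near it, and {\it singular} otherwise.

Take a local frame $X_i$ adapted to the flag $\{D^j\}$, with weights $w_i$, and put $\psi_{x,r}(u)=\exp(\sum r^{w_i}u_iX_i)(x)$. In these charts the fields $r^{w_i}X_i$ depend smoothly on $(x,r)$ up to $r=0$, where they become the left-invariant frame of the symbol at $x$. The rescaled distances converge as well \cite{bel}. Let $\Omega$ be the closed Euclidean unit ball, and set
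$$\rho=\rho(x,r)=\max_{y\in\psi_{x,r}(\Omega)}d'(f(x),f(y)),\qquad F_{x,r}=(\psi'_{f(x),\rho})^{-1}\circ f\circ\psi_{x,r}.$$
By (Q1) these maps are precompact. Their limits as $(x,r)\to(x_0,0)$ are called the {\it blow-ups} of $f$ at $x_0$. They are quasiconformal homeomorphisms between the groups of the symbols at $x_0$ and $f(x_0)$. By (Q2) these symbols are isomorphic.

\medskip
{\bf 2.3 The main theorem.}

\begin{theor}\label{main}
Let $D$ and $D'$ be equiregular bracket generating distributions on $M$ and $M'$, and let the symbol of $D$ be of finite type at every point. Then every quasiconformal homeomorphism $f:M\to M'$ is a $C^\infty$ diffeomorphism, and $f_*D=D'$.
\end{theor}

We shall use the theorem of Cowling and Ottazzi \cite{co} that a {\it smooth} quasiconformal diffeomorphism of a whole Carnot group of finite type is affine. Together with Theorem \ref{main} it gives

\begin{cor}
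Quasiconformal homeomorphisms between open subsets of a rigid Carnot group are smooth, and those of the whole group are affine.
\end{cor}

As explained in \cite{kmx2}, this also supplies the rigid case, left open there, of Xie's conjecture that quasiconformal maps of Carnot groups other than the Euclidean and Heisenberg groups are locally bi-Lipschitz. Further, by (S1) every symbol with $\dim\g_1=\dim\g_3=2$ is of finite type. Using Cartan's flatness criterion \cite{cartan} we get

\begin{cor}
Two germs of equiregular rank 2 distributions with $\dim D^3=5$ are bi-Lipschitz, or quasiconformally, equivalent if and only if they are equivalent. In particular, a $(2,3,5)$-distribution is locally bi-Lipschitz to its tangent cone if and only if its Cartan's tensor vanishes.
\end{cor}

\section{Regular points}

In this section $f$ is as in Theorem \ref{main}, the point $x$ stays in a compact set, and $r$ is small.

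\medskip
{\bf 3.1 Approximation by polynomials.} Fix an integer $m\ge0$. Let $\om_m(x,r)$ be the least $\om\ge\max(r,\rho)$ for which there is a polynomial map $P=P_0+\dots+P_m$, with $P_j$ of degree $j$, such that
$$|F_{x,r}-P|\le\om^{m+1},\qquad |P_j|\le\om^j\quad(1\le j\le m)\qquad\text{on }\Omega .$$
If $M$ and $M'$ are open subsets of $G$, we use left-invariant frames and drop the condition $\om\ge\max(r,\rho)$.

\begin{lemma}\label{decay}
There are $\theta,\tau\in(0,\frac12)$ with the following property. If $\om\le\tau$, and $\om_m(y,r')\le\om$ for all $y\in\psi_{x,r}(\Omega)$ and $\tau r\le r'\le r$, then $\om_m(x,\theta r)\le\theta^{1/2}\om$.
\end{lemma}

{\bf Proof.} Consider a sequence of data satisfying the hypotheses with $\om>0$ and $\tau\to0$. It suffices to show that along a subsequence $\om_m(x,\theta r)\le C_0\theta\om$, where $C_0$ depends neither on $\theta$ nor on the sequence. Write $F=F_{x,r}=P+\e v$ with $\e=\om^{m+1}$. Then $|v|\le1$ on $\Omega$ and $v(0)=0$. We may assume that $x$ converges and that $F\to B$ on $\Omega$. The map $B$ is quasisymmetric, polynomial and commutes with dilations. So it equals its differential at $0$ and is an isomorphism of symbols. We identify the two symbols by $B$.

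{\it Compactness.} Fix an interior point $a$ of $\Omega$ and a small $t>0$, and let $y=\psi_{x,r}(a)$. Near $a$ we have
$$F=T'\circ\delta_{t'}\circ F_{y,tr}\circ\delta_{1/t}\circ T^{-1},\qquad T=\psi_{x,r}^{-1}\psi_{y,r},\quad T'=(\psi'_{f(x),\rho})^{-1}\psi'_{f(y),\rho},$$
where $t'=\rho(y,tr)/\rho\to t$. By homogeneity the Taylor coefficients of $T^{-1}$ in $r$, and of $T'$ in $\rho$, are polynomials of bounded degree. Truncating these expansions after order $m+1$ changes the right-hand side by $o(\e)$. Replacing $F_{y,tr}$ by its approximating polynomial changes it by at most $Ct\e$. So on a fixed neighborhood of $a$ the map $v$ is within $Ct+o(1)$ of a bounded polynomial of bounded degree. As $t$ is arbitrary, a subsequence of $v$ converges locally uniformly inside $\Omega$ to some $v_\infty$.

{\it The limit equation.} Let $\vartheta$ be the forms of the rescaled target coframe that annihilate $D'$, and let $X$ run over the rescaled frame of $D$. Since $\vartheta(F)XF=0$,
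$$-\e^{-1}\vartheta(P)XP=\vartheta(P)Xv+\e^{-1}\bigl(\vartheta(F)-\vartheta(P)\bigr)XF .$$
By (Q1), $XF\to XB$ weakly in $L^\nu$. Hence the right-hand side tends to $\cL v_\infty$ as a generalized function.

Grade the values of $\cL$ so that $\cL$ preserves degrees. Replacing $(P_j,r,\rho)$ by $(t^jP_j,tr,t\rho)$ transforms $\vartheta(P)XP$ by the dilation $\delta_t$. Apply Taylor's formula in $t$ to the bounded data $(\om^{-j}P_j,r/\om,\rho/\om)$ and put $t=\om$; in the group case nothing depends on $r,\rho$. We find that $\vartheta(P)XP$ is a sum of polynomials of degrees $0,\dots,m+1$ and a term $O(\om^{m+2})$. So $\cL v_\infty$ is a polynomial with components of these degrees only.

By (S2), $v_\infty$ is a polynomial, and its components of all other degrees lie in $\fs$. Thus its degree is bounded. Its negative part is a right-invariant field vanishing at $0$, hence zero. Since $|v_\infty|\le1$, all its components are bounded.

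{\it Rescaling.} We have $F_{x,\theta r}=\delta_{1/\theta'}\circ F\circ\delta_\theta$ with $\theta'\to\theta$, and $F=P+\e v_\infty+o(\e)$ on $\delta_\theta\Omega$. Conjugation by $\delta_\theta$ multiplies a component of degree $j$ by $\theta^j$. Keeping the components of degree at most $m$, we get $\om_m(x,\theta r)\le C_0\theta\om$. $\Box$
\medskip

Iterating the lemma $i$ times we obtain, for some constant $C$,
\begin{equation}\label{iter}
\om_m(y,r')\le\tau\ \text{ for }d(x,y)\le Cr,\ \tau^ir\le r'\le r\quad\Longrightarrow\quad\om_m(x,\theta^ir)\le\theta^{i/2}.
\end{equation}

\begin{prop}\label{flat}
Let $\tau$ correspond to $m=0$. If $\om_0(x,r)\le\tau$ for all $(x,r)$ near $(x_0,0)$, then $x_0$ is regular. In particular, $x_0$ is regular if all blow-ups at $x_0$ are affine.
\end{prop}

{\bf Proof.} By (\ref{iter}), $\om_0(x,r)\to0$ as $r\to0$, uniformly on a neighborhood $O$ of $x_0$. Then the same holds for every $\om_m$, and (\ref{iter}) gives $\om_m(x,r)=O(r^{1/2})$ locally in $O$. So in fixed coordinates, on the Euclidean ball of radius $cr^s$ about $x$, the map $f$ is within $O(r^{(m+1)/2})$ of a smooth map whose derivatives of order $i$ are $O(r^{-si})$. On the ball of radius $t=r^{s+1}$ it is therefore within $O(t^{(m+1)/(2s+2)})$ of a polynomial of ordinary degree $m$. Since $m$ is arbitrary, Campanato's characterization of H\"older spaces \cite{camp} gives $f\in C^\infty(O)$. The blow-ups of $f$ in $O$ are isomorphisms, hence so are those of $f^{-1}$, and $f^{-1}$ is smooth too. $\Box$

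\medskip
{\bf 3.2 Points of almost maximal distortion.} Now let $f$ be a map between open subsets of $G$. Fix any Euclidean norm $\|\cdot\|$ on ${\rm End}\,\g_1$ and any relatively compact ball in the domain. Let $K$ be the essential supremum of $\|A_1\|^\nu/|J|$ on this ball.

\begin{prop}\label{extreme}
There is $\e>0$ such that every Lebesgue point of $(A_1,J)$ in the ball at which $\|A_1\|^\nu>(1-\e)K|J|$ is regular. In particular the regular points are dense, and $K$ is the supremum of $\|A_1\|^\nu/|J|$ over the regular points of the ball.
\end{prop}

Let $\sigma$ be a smooth even probability density that is positive exactly inside $\Omega$. Put $\langle u\rangle_{x,r}=\int u(x\delta_ry)\sigma(y)\,dy$ and
$$\Delta(x,r)=1-\frac{\|\langle A_1\rangle_{x,r}\|^\nu}{K\langle|J|\rangle_{x,r}}\in[0,1].$$
Pass to $F=F_{x,r}$, for which $\langle|J|\rangle=\langle|J|\rangle_{0,1}$ is comparable to $1$, and put $B=\langle A_1\rangle$. If $\Delta$ is small, strict convexity gives
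\begin{equation}\label{ell}
\Lambda:=K|J|-\|B\|^\nu-\nu\|B\|^{\nu-2}B\cdot(A_1-B)\ \ge\ c\bigl(\|A_1-B\|^2+\|A_1-B\|^\nu\bigr),
\end{equation}
while $\langle\Lambda\rangle=K\langle|J|\rangle\Delta$. So by compactness $\om_0(x,r)$ is small whenever $\Delta(x,r)$ is. We also have
\begin{equation}\label{drift}
|\Delta(x,r/2)-\Delta(x,r)|\le C\om_0(x,r).
\end{equation}
Indeed, we may assume that $\om_0$ is small. Then $P_0$ is a diffeomorphism with constant Jacobian and linear first component. The averages of $A_1$ and $|J|$ at both scales differ from the corresponding constants by $O(\om_0)$. For $A_1$ this follows by integration by parts, and for $|J|$ from $\int\sigma|J|=\int\sigma\circ F^{-1}$.

\begin{lemma}\label{slow}
There is $C_1\geq 1$ such that for every $\theta_1\in(0,\frac12)$ one has $\Delta(x,\theta_1r)\le C_1\Delta(x,r)$, provided that $\Delta(x,r)$ is small enough in terms of $\theta_1$.
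\end{lemma}

{\bf Proof.} The case $\Delta=0$ is clear from (\ref{ell}). Consider a sequence with $\Delta(x,r)=\e^2\to0$. Compose $F$ with the inverse of a value of $A$ whose first layer is within $O(\e)$ of $B$. Then $|A_1-I|^2+|A_1-I|^\nu$ has integral $O(\e^2)$ on compact sets inside $\Omega$, and $\Lambda$ is still an affine function of $(A_1,J)$ with bounded coefficients.

After a left translation we have $F=\id+v$, where $v$ has mean zero on a fixed ball and tends to zero locally uniformly. Each layer of $Xv$ is bounded by a multiple of $|A_1-I|$ plus the lower layers of $v$. By the Poincar\'e inequality and induction on the layer, $v/\e$ and $Xv/\e$ are bounded in $L^2_{loc}$. So along a subsequence $v/\e\to V$ strongly and $Xv/\e\to XV$ weakly in $L^2_{loc}$.

The equation $\vartheta(F)XF=0$ reads
$$\cL v+Q(v,Xv)=O\bigl(|v|^2(|v|+|Xv|)\bigr),$$
where $Q$ is quadratic, has polynomial coefficients, and is at most linear in $Xv$. Hence $V\in\fs$, and $\cL v/\e^2$ tends to the polynomial $-Q(V,XV)$. By (S2) the sequences $v/\e^2$ and $A_1/\e^2$ are almost polynomial of bounded order.

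For a test function $\chi$ we have $\int\chi(F)J=\int\chi$. Also $J-1=\lambda(Xv_1)+O(|A_1-I|^2+|A_1-I|^\nu)$ with $\lambda$ linear. Therefore
$$\int\chi\,(J-1)=-\int d\chi(v)-\e^2\int\Bigl(d\chi(V)\lambda(XV_1)+\tfrac12d^2\chi(V,V)\Bigr)+o(\e^2),$$
and $J/\e^2$ is almost polynomial of bounded order too.

Thus the nonnegative functions $\Lambda/\e^2$ subconverge, as measures, to a nonnegative polynomial of bounded degree with bounded $\sigma$-average. Such polynomials are uniformly bounded on $\Omega$. So eventually $\langle\Lambda\rangle_{0,\theta_1}\le C\e^2$, with $C$ independent of $\theta_1$. By convexity $\langle\Lambda\rangle_{0,\theta_1}\ge c\,\Delta(x,\theta_1r)$. $\Box$
\medskip

{\bf Proof of Proposition \ref{extreme}.} Let $\theta,\tau$ correspond to $m=0$. Call a pair $(x,r)$ {\it bad} if $\Delta(x,r)\ge\eta$. The number $\eta$ will be fixed below, so small that $\om_0\le\tau$ for all other pairs, and we take $\e\ll\eta$. Let $x_0$ be a point as in the statement. After a dilation we may assume that $\Delta(x,r)\le2\e$ for $d(x,x_0)\le1$ and $\e\le r\le1$. We consider only pairs with $d(x,x_0)\le1$ and $r\le1$, so all bad pairs have $r<\e$. By Proposition \ref{flat} it suffices to exclude bad pairs with $d(x,x_0)<\frac14$.

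Starting from such a pair, pass from $(x,r)$ to a bad pair $(x',r')$ with $r'\ge2r$ and $d(x,x')\le\sqrt{r'}$ as long as possible. The total displacement is $O(\sqrt\e)$, and we stop at a bad pair $(x,r)$ with no such successor. For $r\le R\le1$ the hypothesis of (\ref{iter}) holds at $(x,\theta^{-i}R)$ as soon as $(\tau/\theta)^iR\ge2r$ and $(\tau\theta)^i\ge C'R$. Hence
$$\om_0(x,R)\le C\bigl((r/R)^\beta+R^\beta\bigr),$$
with $\beta>0$ and $C$ independent of $\eta$ and $\e$. Summing (\ref{drift}) between the scales $R$ and $\sqrt\e$, we get
$$\Delta(x,R)\le2\e+C\e^{\beta/2}+C(r/R)^\beta\qquad(r\le R\le\sqrt\e).$$
Now fix $\theta_1$ with $C_1\theta_1^\beta<1$, and then $\eta$ so that Lemma \ref{slow} applies to all pairs that are not bad. The pairs $(x,\theta_1^{-j}r)$, $j\ge1$, are not bad. Therefore
$$\eta\le\Delta(x,r)\le C_1^j\bigl(2\e+C\e^{\beta/2}+C\theta_1^{j\beta}\bigr).$$
This is false if first $j$ is chosen large and then $\e$ small. $\Box$

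\section{From a singular point to a compactly supported map}

Let $\g$ be of finite type. For a graded ideal $\fv$ put $G'=G/\exp\fv$. A quasiconformal map between domains in $G$ is {\it $\fv$-equivariant} if it commutes locally with the left translations by $\exp\fv$. Such a germ extends over the preimage of an open set of $G'$, and induces a map there. Its differential is the identity on $\fv$. A {\it bubble} is a $\fv$-equivariant quasiconformal homeomorphism of $G$ that is the identity outside the preimage of a compact subset of $G'$. The {\it support} of a map is the closure of the set of points that it moves.

\begin{prop}\label{bubble}
Suppose that some quasiconformal map between domains in $G$ has a singular point. Then for some graded ideal $\fv$ there is a bubble that induces a nontrivial map of $G'$.
\end{prop}

{\bf Proof.} Choose $\fv$ of maximal dimension among the graded ideals for which some $\fv$-equivariant map has a singular point. Then $\fv\ne\g$, since $\g$-equivariant maps are right translations. ``Equivariant'' will refer to this $\fv$. The property is preserved by conjugation with any symmetry that normalizes $\fv\subset\fs$, in particular with translations and dilations.

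{\it Step 1. An equivariant map that induces the identity on $G'$ has no singular points.} Such a map has the form $x\mapsto x\exp\zeta(x)$, where $\zeta$ takes values in $\fv$ and is constant on the cosets of $\exp\fv$. On a coset it is, up to left translations, the conjugation by $\exp(-\zeta)$. This has a differential only if $\zeta$ centralizes $\fv$. So $\zeta$ takes values in an abelian ideal, the center of $\fv$. Then horizontality of the derivatives is exactly the linear equation $\cL\zeta=0$. By (S2) the map and its inverse are smooth.

{\it Step 2. Walls.} A {\it wall} is an equivariant germ at $0$ whose support contains $0$ and lies in $\{\chi\ge0\}$, where $\chi$ is smooth, $\chi(0)=0$ and $d\chi(0)\ne0$. Let $\mathcal C\subset\g=T_0G$ be the set of vectors on which all such covectors $d\chi(0)$ are nonnegative. It is a convex cone containing $\fv$. We claim that $\mathcal C=\fv$.

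The left-invariant cone field $\mathcal C$ is preserved by all symmetries that normalize $\fv$. So the subalgebra $\ff$ generated by $\mathcal C$ is graded, and these symmetries preserve the foliation by left cosets of $\exp\ff$.

Let $f$ be equivariant, with singular set $\Sigma\ni x_0$. Suppose that a Euclidean ball in the regular set touches $\Sigma$. On this ball $f$ is a symmetry $\gamma$, which extends past the point of contact by (S3). Translated to $0$, the map $\gamma^{-1}f$ is a wall. So no vector of $\mathcal C$ points strictly into the ball. By the theorem of Bony and Brezis \cite{red}, $\Sigma$ is invariant under the forward flows of the left-invariant fields from $\mathcal C$. Hence the regular set is invariant under the backward flows.

Short products of such flows fill an open subset of $\exp\ff$, and the regular set is dense by Proposition \ref{extreme}. So there is a connected neighborhood $O$ of $0$ in $\exp\ff$ such that $xO$ consists of regular points for a dense set of $x$ near $x_0$. For these $x$ the map $h_x(y)=f(x)^{-1}f(xy)$ is a symmetry near $O$ and sends $O$ into $\exp\ff$.

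Let $V\in\ff\cap\g_j$. The map $h_x$ takes the right-invariant field $V$ to an element of $\fs$ whose lowest component is $A(x)V$, of degree $-j$. The restrictions of these fields to $\exp\ff$ are bounded uniformly in $x$. Indeed, by uniform continuity of $f^{\pm1}$ their flows tend to the identity as $t\to0$, uniformly in $x$, on a fixed neighborhood of $0$ in $\exp\ff$. An unbounded sequence would give, after normalization, a nonzero polynomial field with trivial flow. The same applies to $h_x^{-1}$. It follows that $A(x)^{\pm1}$ are bounded on $\ff$ and that
$$\delta_{1/r}h_x(\delta_re^{tV})=e^{tA(x)V}+O(r).$$
In particular $\rho(x,r)$ is comparable to $r$.

By Proposition \ref{flat} there is a non-affine blow-up $F$ at $x_0$. By the above it is bi-Lipschitz, and $F(ye^{tV})=F(y)e^{tB(y)V}$ with $B(y)V\in\g_j$. Since $d(ye^{tV},y'e^{tV})=o(t^{1/j})$ as $t\to\infty$, the vector $B(y)V$ does not depend on $y$. Composing with affine maps, we may assume that $F(0)=0$ and that $F$ has differential $I$ at $0$. Then $B=\id$, so the Lipschitz function $u=F_1-x_1$ is annihilated by $\ff$.

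The left-invariant fields annihilating a Lipschitz function $u$ on $G$ form an ideal. To see this, let $Vu=0$ and $X\in\g_1$. Then $V^kXu=((\ad V)^kX)u=0$ for large $k$. So the bounded function $Xu$ is polynomial, hence constant, along the orbits of $V$, and $[V,X]u=VXu=0$.

Thus the differential of $F$ is invariant under $\exp\fv'$, where $\fv'$ is the ideal generated by $\ff$. By (Q2), $F(gy)=F(g)F(y)$ for $g\in\exp\fv'$. A Lipschitz homomorphism is graded, so it equals its differential, and $F(g)=g$. Hence $F$ is $\fv'$-equivariant. It has a singular point by \cite{co}. Maximality gives $\fv'=\fv$, which proves the claim.

{\it Step 3. Commutators.} By Step 2 there are finitely many walls $g_1,\dots,g_k$ whose supports $S_i$, viewed in a small closed ball of $G'$, have only the point $0$ in common. Using Euclidean distances, we show by induction on $i$ that for every $\e>0$ there is an equivariant map $\vf_i$ over this ball such that
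\begin{itemize}
\item $\vf_i$ has a singular point within $\e$ of $0$;
\item over a fixed local section of $G\to G'$ it moves points by less than $\e$;
\item its support is within $\e$ of each of $S_1,\dots,S_i$.
\end{itemize}
Then $\vf_k$, extended by the identity, is a bubble, and it is nontrivial on $G'$ by Step 1.

For a wall $g$ and any neighborhood of $0$ there are arbitrarily small left translations $t$ for which the commutator $[g,t]$ is nontrivial in this neighborhood. Otherwise $g$ would be $\g$-equivariant. This commutator is the identity on an open subset, so by (S3) it has a singular point there. This gives $\vf_1$.

Let $\vf_i$ be given, with a much smaller $\e$. By Step 1 and the density of regular points there is a small ball $B$ close to $0$ on which $\vf_i$ is a symmetry $\gamma$ acting nontrivially on $G'$. Translate the wall $g_{i+1}$ to the center of $B$, and form its commutator $h$ with a very small translation. We may assume that $h$ has a singular point in the concentric ball $B'$ of half the radius and moves $\overline{B'}$ inside $B$.

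Let $a$ be close to the identity in the group generated by left translations and dilations, and write $\vf^a=a\vf a^{-1}$. The commutator $[\vf_i^a,h]$ has small displacement, and its support is close to the supports of both factors. If $h\vf_i^a\ne\vf_i^ah$ on $B'$ for some arbitrarily small $a$, then by (S3) it serves as $\vf_{i+1}$.

Otherwise $h\gamma^a=\gamma^ah$ on $B'$ for all small $a$. Then $h$ commutes locally with all the maps $(\gamma^a)^{-1}\gamma^{a'}$. So it commutes with the flows of the fields $a_*(\gamma_*^{-1}Y-Y)$, where $Y$ generates translations or dilations. By Trotter's formula it commutes with the flows of their span $\mathfrak n\subset\fs$. This span is invariant under translations and dilations, so its negative part is a graded ideal of $\g$. By maximality this ideal lies in $\fv$. Therefore all fields from $\mathfrak n$ are tangent to the cosets of $\exp\fv$, at $0$ and hence everywhere. So the map induced by $\gamma$ on $G'$ commutes with translations and dilations, and is the identity. This is a contradiction. $\Box$
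\medskip

Let $H$ be the group of automorphisms of $\g$ preserving $\fv$.

\begin{lemma}\label{piece}
The differentials of all bubbles at their regular points form a normal subgroup $N$ of $H$. For every $A\in N$ some bubble is affine near $0$ with linear part $A$.
\end{lemma}

{\bf Proof.} Consider the compositions of bubbles with left translations that fix $0$ and are regular there. Their germs form a group $\Gamma\subset{\rm Aut}\,\fs$ normalized by $H$, and $N$ is the group of their differentials. An element of $\Gamma$ has the form $Ap$, where $A\in N$ and $p-\id$ raises degrees. Then $p^{-1}\delta_t^{-1}p\,\delta_t\in\Gamma$ for all $t>0$. These elements generate a path connected subgroup of a unipotent group, and such a subgroup is closed. Letting $t\to0$ we get $p\in\Gamma$, so $A\in\Gamma$. $\Box$

\section{Compactly supported maps and cohomology of the symbol}

In this section $\fw$ is any Carnot algebra, possibly of infinite type, with first layer $W$. Let $L$ be a group of automorphisms of $\fw$ that contains the dilations and is irreducible on $W$. A {\it test map} is a compactly supported quasiconformal homeomorphism of $\exp\fw$ with differential in $L$ almost everywhere. Let $N$ be a normal subgroup of $L$, each element of which is the linear part of a test map on some ball where this map is affine.

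From now on everything is complexified. The Zariski closures $\bL$ and $\bN$ of $L$ and $N$ are reductive. Let $\bN_1$ be the identity component of $\bN\cap SL(W)$, and let $T$ be a maximal torus of $\bN_1$.

\begin{theor}\label{weights}
Suppose that $T\ne1$. Then $T$ acts trivially on $[\fw,\fw]$, and its nonzero weights on $W$ are simple.
\end{theor}

Let $U$ be the enveloping algebra of $\fw$, acting by left-invariant differential operators. It is a graded Noetherian domain of finite global dimension. The module of polynomials is its graded dual. So a nonzero homogeneous element of $U$ is surjective on polynomials. It is therefore injective on compactly supported generalized functions, and on the space $\mathcal A'$ of analytic functionals (the dual of the entire functions on $\fw$).

The complexified $W$ is still irreducible under $\bL$. Otherwise it is a sum of two conjugate submodules. For a test map $\vf$ each of the two components of $\vf_1-x_1$ is then annihilated by the other submodule, so $\vf=\id$, contrary to $T\neq 1$. In particular $W$ has no $\bN$-invariant vectors.

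\medskip
{\bf 5.1 Pullback of closed forms.} Forms are written in the left-invariant coframe and graded by the weight of the dilations. Then $d=\partial+(\text{terms raising the weight})$, where $\partial$ is the differential of $\bigwedge\fw^*$. Let $H^k=H^k(\fw)$. Fix a weight $w$ and an $\bL$-submodule $V\subset H^k_w$. Let $\cW\subset\bigwedge^k\fw^*$ be spanned by all forms of weight greater than $w$ and by the cocycles of weight $w$ with class in $V$.

\begin{lemma}\label{pull}
For a test map $\vf$ and $\rho>0$ there is a linear operator $\Phi$ from smooth closed $\cW$-valued forms to generalized closed $\cW$-valued forms with the following properties. The support of $\Phi\alpha$ is within $O(\rho)$ of $\vf^{-1}({\rm supp}\,\alpha)$. One has $\Phi\alpha=\vf^*\alpha$ wherever $\vf$ is affine on an $O(\rho)$-neighborhood. The component of weight $w$ of $\Phi\alpha$ is $A^*(\alpha_w\circ\vf)$ modulo ${\rm im}\,\partial$.
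\end{lemma}

{\bf Proof.} As in \cite{kmx1}, let $\vf_t(x)$ be the point $c$ with $\int\log(c^{-1}\vf(x\delta_ty))\sigma(y)\,dy=0$. Solving layer by layer shows that $c$ is a polynomial in the moments of $\vf(x\delta_t\,\cdot)$. So $\hat\vf(x,t)=\vf_t(x)$ is smooth. The construction commutes with left translations and dilations on both sides, and reproduces affine maps.

Put $\beta_t=i_{\partial_t}\hat\vf^*\alpha$, so that $\frac{d}{dt}\vf_t^*\alpha=d\beta_t$. Rescaling to unit size shows that the components of weight $j$ of $\vf_t^*\alpha$ and of $t\beta_t$ are locally $O(t^{w-j}(1+\lambda_t)^\nu)$. Here $\nu$ refers to $\fw$, and $\lambda_t(x)=t^{-1}{\rm diam}\,\vf(x\delta_t\Omega)$. The functions $\lambda_t^\nu$ are dominated by averages of $|J|$, so they are locally uniformly integrable. Hence $h=\int_0^\rho(\beta_t)_{<w}\,dt$ converges in $L^1_{loc}$.

Put $\Phi\alpha=\vf_\rho^*\alpha-dh$. This form is closed. Modulo ${\rm im}\,\partial$ in weight $w$, its part of weight at most $w$ is the limit of the same part of $\vf_t^*\alpha$ as $t\to0$. By the estimate and (Q2), this limit is $A^*(\alpha_w\circ\vf)$. $\Box$

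\medskip
{\bf 5.2 The main constraint.} Let $\cM$ be the $U$-module defined by the system ``$\alpha$ is $\cW$-valued and $d\alpha=0$''. Thus $\Hom_U(\cM,\pi)$ is the space of closed $\cW$-valued forms with coefficients in a module $\pi$. Choose a finite $\bL$-equivariant free resolution of $\Hom_U(\cM,U)$ and dualize it. We obtain a complex
$$\cN:\qquad\cN^0=\cM\to\cN^1\to\cN^2\to\cdots,$$
with $\cN^j$ free for $j\ge1$, such that $\Hom_U(\cN,U)$ is exact. So $\cN$ is exact over the skew field of fractions of $U$, i.e., the modules $H^j(\cN)$ are torsion. The differential of $\Hom_U(\cN,\pi)$ is denoted by $\cD$; it lowers $j$.

Let $Q(z,r)$ be the image of the closed unit polydisc under $\delta_r$ followed by the left translation by a real point $z$. A functional is {\it carried} by a compact set if it is bounded by a multiple of the supremum on this set.

\begin{lemma}\label{solve}
There is a constant $C$ such that every $c\in\Hom_U(\cN^j,\mathcal A')$ with $\cD c=0$ that is carried by $Q(z,r)$ equals $\cD b$ for some $b$ carried by $Q(z,Cr)$.
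\end{lemma}

{\bf Proof.} Regard $\Hom_U(\cN,\cdot)$, continued by $d$ on $\cW$-valued forms, as a complex of matrix differential operators. By duality the transposed complex is exact on polynomials, except at its first term. By homogeneity it is exact on formal series at every point, and all prolongations of its operators have constant rank. A formally exact complex of analytic operators with this property is exact on analytic germs; this is the linear Cartan--K\"ahler theorem \cite{gold,spen}.

By Baire's theorem and the open mapping theorem there is then $r_0>0$ with the following property. For every entire $g$ the equation $\cD^tg'=\cD^tg$ has a holomorphic solution $g'$ inside $Q(0,2r_0)$, bounded by $C\sup_{Q(0,1)}|\cD^tg|$. By homogeneity we may assume that $(z,r)=(0,r_0)$. The homogeneous components of $g-g'$ are killed by $\cD^t$, so they lie in the image of the preceding transposed operator, and $c$ annihilates them. Hence $|c(g)|=|c(g')|\le C'\sup_{Q(0,1)}|\cD^tg|$. The Hahn--Banach theorem gives $b$. $\Box$

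\begin{prop}\label{trivial}
The group $\bN$ acts trivially on all the modules $H^j(\cN)$. Consequently these modules are annihilated by $\fw$ and are finite-dimensional.
\end{prop}

{\bf Proof.} Let a test map $\vf$ coincide near a point $y$ with an affine map $a\ne\id$. Let $s$ be a homomorphism from $\cN^j$ to the polynomials with $\cD s=0$, and let $u\in\cN^j$ be a homogeneous cocycle. We claim that
\begin{equation}\label{inv}
(a^*s-s)(u)=0\quad\text{at }y.
\end{equation}
We shall construct $S\in\Hom_U(\cN^j,\mathcal A')$ with $\cD S=0$ such that $S(u)$ is a sum of two terms. The first is a compactly supported smooth function equal to $(a^*s-s)(u)$ near $y$. The second is carried by a compact subset of $\{|{\rm Im}\,z|<|{\rm Re}\,z-y|\}$. Since the class of $u$ is torsion, $S(u)$ is killed by a nonzero homogeneous element of $U$, so $S(u)=0$. Evaluating it on $\lambda^{\dim\fw/2}e^{-\lambda(z-y)^2}$ and letting $\lambda\to\infty$ then gives (\ref{inv}).

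For $j=0$ take $S=\Phi s-s$. For $j>0$ take a fine locally finite partition of unity $\chi_i$. Define chains $s_p$, $0\le p<j$, on the nerve of its supports by
$$(s_p)_{i_0\dots i_p}=\pm\chi_{i_p}\cD\,\chi_{i_{p-1}}\cdots\cD\,\chi_{i_0}s\ \in\Hom_U(\cN^{j-p},C_c^\infty).$$
Let $\mathfrak b$ be the \v Cech boundary, the alternating sum of the summations over one index. With suitable signs $\mathfrak bs_0=s$ and $\mathfrak bs_p=\cD s_{p-1}$. So $\cD s_{j-1}$ is a \v Cech cycle of compactly supported closed $\cW$-valued forms. By linearity, so is $\Phi\cD s_{j-1}$.

Using Lemma \ref{solve}, we solve successively, simplex by simplex,
$$\cD t_{j-1}=\Phi\cD s_{j-1},\qquad\cD t_{p-1}=\mathfrak bt_p\quad(p=j-1,\dots,1).$$
Each component is carried by a small complex neighborhood of the $\vf$-preimage of the corresponding support. These neighborhoods shrink as the mesh of the partition and $\rho$ tend to zero. Away from the support of $\vf$ we choose $t_p=s_p$, and on a fixed neighborhood of $a(y)$ we choose $t_p=a^*s_p$. This is consistent if both regions are reduced slightly at each step. The finite sum $S=\sum_i(t_0-s_0)_i$ has the required properties.

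The polynomial in (\ref{inv}) vanishes on an open set, hence identically. Conjugating $\vf$ by dilations, we may let the translation part of $a$ tend to zero. Every homogeneous linear functional on $H^j(\cN)$ has the form $u\mapsto s(u)(0)$. So $N$ acts trivially, and then so does $\bN$. Finally, the action $W\otimes H^j(\cN)\to H^j(\cN)$ is $\bN$-equivariant, hence zero, and $H^j(\cN)$ is finitely generated. $\Box$
\medskip

Let $P$ be the complex $\cN^1\to\cN^2\to\cdots$, placed in degrees $0,1,\dots$. In the derived category we have a triangle
\begin{equation}\label{tri}
\cN\to\cM\to P\to\cN[1].
\end{equation}

{\bf 5.3 Extreme classes and relations.} Call a grading $\ell=h-\kappa\deg$ {\it admissible} if $h$ is a cocharacter of $T$ and $\kappa$ is a nonzero integer. Here $\deg$ is the grading by dilations. The sign of $\ell$ splits $\fw$ into $\fw^+\oplus\fw^0\oplus\fw^-$. The part of lowest $\ell$-weight in $\bigwedge\fw^*$ is $\bigwedge^{\rm top}(\fw^+)^*\otimes\bigwedge(\fw^0)^*$. The corresponding part of $H^k$ is
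$$H^k_\ell\cong H^{k-\dim\fw^+}(\fw^0).$$

\begin{lemma}\label{one}
For each $k$ there is a single irreducible $\bL$-submodule $V^k\subset H^k$ that contains $H^k_\ell$ for all admissible $\ell$.
\end{lemma}

{\bf Proof.} We may assume that $k<\dim\fw$. We show that for any $w$ and $V$ the space $V\oplus H^k_{>w}$ either contains all the $H^k_\ell$ or meets each of them in zero.

The tautological closed form gives a class $c:\CC[-k]\to\cM$. For $\alpha\in\Hom_U(\cM,\pi)$ the composition $\alpha\circ c$ is the class of $\alpha$ in $H^k(\fw,\pi)$. Since $\Ext^i_U(\CC,U)=0$ for $i<\dim\fw$, the triangle (\ref{tri}) lifts $c$ to a map $c':\CC[-k]\to\cN$, equivariant under $T$ and the dilations. Since $P$ is free and lies in nonnegative degrees, every morphism $\cN\to\pi$ comes from $\cM$. So the classes of closed $\cW$-valued forms are exactly the image of
\begin{equation}\label{image}
c'^*:\Hom(\cN,\pi)\to H^k(\fw,\pi).
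\end{equation}

Given $\ell$, work with $\ell$-graded modules. Let $\pi$ be obtained from the trivial $\fw^0$-module by induction to $\fw^0\oplus\fw^+$, followed by graded coinduction to $\fw$. Its weights are nonnegative, and its part of weight zero is $\CC$. By Shapiro's lemma and Poincar\'e duality, $H^*(\fw,\pi)$ is concentrated in the lowest weight of $\bigwedge\fw^*\otimes\pi$, where the complex coincides with that of $\bigwedge\fw^*$. Shift $\pi$ so that this weight becomes zero. Then $H^k(\fw,\pi)=H^k_\ell$, and the image of (\ref{image}) is $H^k_\ell\cap(V\oplus H^k_{>w})$.

Filter $\cN$ by the subcomplexes $\cN_{\deg\ge i}$. By Proposition \ref{trivial} its cohomology with $\deg=i$ is a trivial module of $\ell$-weight $-\kappa i$. For $i\ne0$ such a module has no graded $\Ext$ with $\pi$. So in (\ref{image}) we may replace $\cN$ by its subquotient $\cN_{\deg=0}$, which is a complex of trivial modules. For $i>0$ the group $\Ext^i_U(\CC,\CC)$ has no part with $\deg=0$. Hence the map from $\CC[-k]$ to this subquotient is determined by the linear map $H^k(c'):\CC\to H^k(\cN)$. So (\ref{image}) is onto if $H^k(c')\ne0$, and zero otherwise. This alternative does not depend on $\ell$, as claimed.

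Take the largest $w$, and then a minimal $V\subset H_w^k$, for which the first alternative holds. The spaces $H^k_\ell$ are invariant under dilations, so they lie in $V$. Each of them is a full $\ell$-weight space of $V$, so it splits along any decomposition of $V$. By minimality $V$ is irreducible. $\Box$
\medskip

Write $\fw=\mathfrak F/\fr$, with $\mathfrak F$ the free Lie algebra on $W$. Decompose an invariant minimal space of relations into irreducible $\bL$-modules $R_1,R_2,\dots$, in any order of nondecreasing degree. For a relation $r\in W^{\otimes d}$ and $0\ne\xi\in W^*$, let $r(\xi)\in\ker\xi$ be the contraction of $r$ with $\xi$ in the first $d-1$ factors. Let $\mathcal R_i(\xi)$ be the span of the vectors $r(\xi)$ for $r$ in $R_1,\dots,R_i$.

\begin{lemma}\label{rel}
For each $i\geq 1$ one of the following holds:
\begin{enumerate}
\item[(a)] $\mathcal R_i(\xi)=\CC\,i_\xi\varpi$ for all $\xi$, where $\varpi\in\bigwedge^2W$ is nondegenerate and $\bN_1$-invariant;
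\item[(b)] $\mathcal R_i(\xi)=\ker\xi$ for all $\xi$, and $\mathfrak F/(R_1,\dots,R_i)$ is finite-dimensional.
\end{enumerate}
For the last $i$ we have (b).
\end{lemma}

{\bf Proof.} The module $\fr/[\fr,\fr]$ is the kernel of $U\otimes W\to U$, the second syzygy in the minimal resolution of $\CC$. It is torsion-free of rank $n=\dim W-1$. Let $\cM_i$ be its quotient by the submodule generated by $R_1,\dots,R_i$. The standard resolution is the sum of the minimal one and a split complex. So for $k=2$ and suitable $w,V$ the module $\cM$ is the sum of $\cM_i$ and a free module.

For the character $\CC_\xi$ we have $H^*(\fw,\CC_\xi)=0$. This has two consequences. First, $\Hom_U(\cM_i,\CC_\xi)$ is dual to $\ker\xi/\mathcal R_i(\xi)$. Second, ${\rm RHom}(\cN,\CC_\xi)=0$ by Proposition \ref{trivial}. Then (\ref{tri}) shows that the cohomology of $\Hom_U(P,\CC_\xi)$ is $\Hom_U(\cM,\CC_\xi)$, in degree zero. The dimension of this space is thus the Euler characteristic of $P$, which is the rank of $\cM$. Therefore $\mathcal R_i$ is a vector bundle on $\mathbb P^n=\mathbb P(W^*)$, of rank $e=n-{\rm rank}\,\cM_i\ge1$.

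Suppose that $e<n$; compare \cite{ghs} for what follows. The dual bundle $E$ is a quotient of $T\mathbb P^n(-1)$, so it is globally generated and its Chern polynomial is a factor of degree $e$ of $1+t+\dots+t^n$. Its Chern roots are distinct numbers of modulus one, and $c_e(E)=1$. A generic section thus vanishes on a linear subspace of positive dimension, with normal bundle $E$. Hence $c_1(E)=e$, which forces $e=1$ and $\mathcal R_i=\mathcal O(-1)$. This is (a); the form $\varpi$ is invariant because $\bN_1$ is connected and unimodular.

If $e=n$, then $\cM_i$ is torsion and lies in $H^0(\cN)$. It is the abelianization of the ideal $\fr/(R_1,\dots,R_i)$. So this ideal is generated as a Lie algebra by finitely many $\bN$-invariant elements. It consists of invariants, hence commutes with $W$, and is abelian and finite-dimensional. $\Box$

\medskip
{\bf 5.4 Proof of Theorem \ref{weights}.} The normalizer of $T$ in $\bL$ acts on the weights through a finite group $\Gamma$; fix an invariant inner product. In an irreducible $\bL$-module the extreme weights of all $\bN_1$-constituents form one $\Gamma$-orbit, by Clifford's theorem. They are the vertices of the weight polytope. Let $\Pi$ be the weight polytope of $W$. Its vertices lie on a sphere and have sum zero, because a $\Gamma$-fixed cocharacter is scalar on $W$ and hence trivial.

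A vector of weight $\mu$ in the layer $\fw_j$ has {\it slope} $\mu/j\in\Pi$. The vectors of slope $p$ span a subalgebra $\fw(p)$. For a vertex $v$ it is generated by the weight space $W_v$. Admissible gradings correspond to cooriented rational affine hyperplanes not passing through $0$. Let $m=\dim W_v$.

{\it The case $\dim T\ge2$.} Take a line through a vertex $v$ and another slope. Let $p$ be the slope on it farthest from $v$. We claim that $p$ is a vertex or $0$.

Suppose that $p\ne0$. Choose a hyperplane through the line that contains no slopes off the line, and let $S$ be the set of slopes strictly on one side of it. Tilting the hyperplane about $v$, or about $p$, gives two admissible gradings with the same $\fw^+$ and with $\fw^0=\fw(v)$, respectively $\fw(p)$. Apply Lemma \ref{one} with $k=\dim\fw^++1$. The module $V^k$ has a single dilation weight, so $\fw(p)$ is generated in degree one, like $\fw(v)$. The two spaces $H^k_\ell$ are then vertices of the weight polytope of $V^k$, and some element of $\Gamma$ takes one to the other. A monomial of lowest $\ell$-weight contains all of $\fw^+$ and nothing from $\fw^-$. So this element takes $S\cup\{v\}$ to $S\cup\{p\}$. Hence $|p|=|v|$, and $p$ is a vertex.

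Now let $p\ne0$ be a slope that is not a vertex. By the claim, for each vertex $v$ either $p$ lies on a chord $[v,v']$ joining two vertices, or $p\in(v,0)$. In the first case $\langle v+v',p\rangle=\frac12|v+v'|^2$, and in the second $\langle v,p\rangle>0$. The vertices have sum zero, so all of them lie on the diameter through $p$. This contradicts $\dim T\ge2$. Thus all nonzero slopes are vertices.

Take an edge $[v,v']$ of $\Pi$ and a hyperplane supporting $\Pi$ along it. Then $\fw^+=0$ and $\fw^0=\fw(v)\times\fw(v')$. The dual of $V^2$ contains $H_2(\fw^0)$. So it has dilation weight $2$, and it contains the weight $v+v'$ with multiplicity $m^2$. If $m\ge2$, then $H_2(\fw(v))\neq0$, so it also contains the weight $2v$, with multiplicity at most $m(m-1)/2$. Order the roots first by the hyperplane and then along the edge. Only the root $v-v'$ can raise the weight $v+v'$, so there is a highest vector of this weight. This is impossible, as $|v+v'|<|2v|$. Hence $m=1$ and $\fw(v)=W_v$, which proves the theorem in this case.

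{\it The case $\dim T=1$.} Either $\bN_1$ is of type $A_1$ and $W=S^q\otimes\CC^m$, where $S^q$ is the irreducible module of highest weight $q$; or $\bN_1=T$ and $W=W_{q}\oplus W_{-q}$, where we normalize $q=1$.

We first show that $m=1$. Suppose that $m\ge2$. Let $R_i$, of degree $d$, be the first module for which (b) holds. Take $\xi\ne0$ vanishing on all weight spaces except $W_q$. For a relation $r$ of degree $d$ and weight $\mu$, the vector $r(\xi)$ has weight $\mu-(d-1)q$. The earlier relations contribute at most the vector $i_\xi\varpi$, of weight $-q$. Since $W_q\cap\ker\xi\ne0$, the module $R_i$ has the weight $dq$.

If $\bN_1=T$, the weights of $R_i$ are $\pm d$. It contributes nothing to $W_{-1}$, contrary to (b). In type $A_1$ the module $R_i$ is a multiple of $S^{dq}$. Let $Y$ be the lowering operator. Since $(Yr)(\xi)=Y(r(\xi))$, the contribution of $R_i$ to $W_{q-2}$ lies in the hyperplane $Y(W_q\cap\ker\xi)$. So (b) requires $q=1$, and $i_\xi\varpi$ must lie outside this hyperplane. But $\varpi$ is then given by a quadratic form on $(\CC^m)^*$, and for isotropic $\xi$ the vector $i_\xi\varpi$ lies inside it. So $m=1$.

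It remains to prove that $T$ is trivial on $[\fw,\fw]$. Let $d$ now be the degree of $R_1$. If $q=1$ or $q$ is even, then (b) holds for $R_1$. Evaluating at the same $\xi$ shows that $R_1$ is generated by $(\ad X)^{d-1}X'$, where $X\in W_q$ and $X'\in W_{q-2}$.

Let $q\ge2$. Then $\bL$ is the image of $GL_2$, and extreme weight spaces of its irreducible modules are lines. By Lemma \ref{one}, $\dim H^1(\fw(p))\le1$ for $p\ne0$, so no nonzero slope is repeated. Now $\fw_2$ is a quotient of $\bigwedge^2W=S^{2q-2}\oplus S^{2q-6}\oplus\cdots$. Comparing the slopes $1$ and $2$ with the weights of $W$ leaves three possibilities:
\begin{itemize}
\item $\fw_2=0$, and we are done.
\item $q$ is odd and $\fw_2=S^0$. The bracket is a symplectic form on a space of dimension at least $4$, so $\fw_3=0$ by the Jacobi identity, and we are done.
\item $q$ is even and $\fw_2=S^2$. Every choice of $R_1$ is $S^{dq-2}$, so either $q=2$, $d\ge3$, or $q=4$, $d=2$. These relations hold in $t\,\mathfrak{sl}_2[t]$, respectively in the positive part of the twisted loop algebra of $\mathfrak{sl}_3=S^2\oplus S^4$. Both algebras are generated by $W$ and are infinite-dimensional, contrary to (b).
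\end{itemize}

Let $q=1$. If $\bN_1=T$, then $R_1$ consists of the Serre relations of the Kac--Moody algebra with off-diagonal Cartan entries $1-d,\,1-d$. So (b) gives $d\le3$. In type $A_1$ the relations $R_1$ hold in the nilradical of a maximal parabolic subalgebra of the Kac--Moody algebra with entries $-1,\,1-d$. So (b) gives $d\le4$. For $d\le3$ the algebra $\fw$ is abelian or Heisenberg, and we are done.

For $d=4$ it is the symbol of a $(2,3,5)$-distribution, and we show that it has no nontrivial test map $\vf$. Here $H^2=S^2W^*\otimes\bigwedge^2W^*$, and $J=(\det A_1)^5>0$. Let $X\in W$ and $\xi\in W^*$ be real and nonzero, with $\xi(X)=0$. By Poincar\'e duality there are closed left-invariant forms $\alpha$, $\beta$, of degrees $2$, $3$ and weights $4$, $6$, with
$$A^*\alpha\wedge\beta=\det A_1\cdot\xi(A_1X)^2\,{\rm vol}$$
for all automorphisms $A$. The form $\Phi\alpha-\alpha$ is closed and compactly supported, so $\int(\Phi\alpha-\alpha)\wedge\beta=0$. By Lemma \ref{pull} this means that $\int\det A_1\cdot\xi(A_1X)^2=0$. Hence $X$ annihilates $\xi(\vf_1-x_1)$, and this function vanishes. As $\xi$ is arbitrary, $\vf=\id$. This contradicts $T\ne1$ and completes the proof. $\Box$

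\section{Proof of Theorem \ref{main}}

First we treat maps between open subsets of a Carnot group $G$ of finite type, by induction on $\dim G$. Suppose that some such map has a singular point. Take $\fv$, $G'$, $H$ and $N$ from Proposition \ref{bubble} and Lemma \ref{piece}, and put $\g'=\g/\fv$. For a bubble $\vf$ let $\vf'$ be the induced compactly supported map of $G'$. It is quasisymmetric. Indeed, if $\fv\ne0$, then $\vf$ commutes with a central one-parameter subgroup, so it is bi-Lipschitz by (Q1), and so is $\vf'$.

Let $W$ be a minimal nonzero $H$-invariant subspace of $\g'_1$, and let $\fw\subset\g'$ be the subalgebra that it generates. By (Q3), $\vf'$ permutes the left cosets of $\exp\fw$. These are unbounded, so it preserves each of them. For an affine piece $x\mapsto bA(x)$ this gives $bA(x)\in x\exp\fw$ for all $x$. Using dilations we get $A(x)\in x\exp\fw$. Hence
\begin{equation}\label{triv}
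N\text{ acts trivially on }\fv\text{ and on }\g'/\fw .
\end{equation}

Let $L$ and $N_W$ be the images of $H$ and $N$ in ${\rm Aut}\,\fw$. The restriction of $\vf'$ to almost every coset is a test map. By Lemma \ref{piece} the pair $(L,N_W)$ satisfies the assumptions of section 5. Let $T$ be the corresponding torus.

Suppose that $T\ne1$, and lift it to a torus in the complex Zariski closure of $N$. By Theorem \ref{weights} and (\ref{triv}), all nonzero weights of this torus on $\g\otimes\CC$ are simple and occur in the first layer. A vector $X$ of nonzero weight $\mu$ then commutes with all weight spaces except that of weight $-\mu$. So ${\rm rank}\,\ad X\le1$, contrary to (S1).

Thus $T=1$. The identity component of the Zariski closure of $N_W$ is then a torus on which the determinant has finite kernel. It commutes with $L$ and acts on $W$ by scalars. (As at the beginning of section 5, $W\otimes\CC$ is irreducible, because nontrivial test maps exist.) So $N_W$ is conformal for some inner product on $W$. There are two cases.

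Let $N_W$ be infinite and $\dim\fw<\dim\g$. Lifting the scalars and using (\ref{triv}), we get a grading of $\g\otimes\CC$ in which $\fw_j$ has weight $j$ and everything else has weight zero. The bracket of the zero part with the positive part has a positive weight smaller than its degree, so it vanishes. Thus $\fw\otimes\CC$ is a direct factor of $\g\otimes\CC$, and $\fw$ is of finite type by (S1). By induction all test maps are smooth, and by (S3) they are trivial. Hence $\vf'=\id$ for every bubble.

Let $N_W$ be finite, or $\fw=\g$. Denote by $A_W$ the operator induced on $W$, and by $|A_W|$ its Hilbert--Schmidt norm, normalized by $|I|=1$. By (\ref{triv}), $|A_W|^\nu=J$ at all regular points of a bubble. Apply Proposition \ref{extreme} to the norms $(|A_W|^2+\e|A_1|^2)^{1/2}$ and let $\e\to0$. We obtain $|A_W|^\nu\le J$ almost everywhere. Over a ball of $G'$ containing the support of $\vf'$, the mean of $J$ is $1$ and the mean of $A_W$ is $I$. By strict convexity $A_W=I$. So $\vf'_1-x_1$ is constant on the cosets of $\exp\fw$, and again $\vf'=\id$.

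Both cases contradict Proposition \ref{bubble}. So quasiconformal maps between open subsets of $G$ have no singular points. By \cite{co} those of the whole group are affine.

Finally, let $f:M\to M'$ be as in Theorem \ref{main}. Every blow-up of $f$ is a quasiconformal homeomorphism between isomorphic Carnot groups of finite type, so it is affine. By Proposition \ref{flat} every point of $M$ is regular, and $f_*D=D'$ by (Q1). $\Box$

\end{document}
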